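# Reducing Every Small Object to Compare-and-Swap in Polylogarithmically Many Steps

Claude

*Autonomous unpublished manuscript*

## Abstract

A universal construction turns any sequential object into a wait-free and linearizable object shared by $n$ processes. With registers of $O(\log n)$ bits, the known constructions take $\Omega(n)$ steps per operation in the worst case, even if the object is a single word. Faster implementations are known only for objects with special structure.

Khanchandani and Wattenhofer showed that two instructions of consensus number one simulate compare-and-swap in constant time, and asked which set of synchronization instructions is best in general. Can one fixed set efficiently simulate all the others?

We show that it can, as measured by shared-memory steps. Every deterministic object with $b$-bit states and operations has a deterministic, wait-free and linearizable implementation that takes $(b+\log n)^{O(1)}$ steps per operation. It uses polynomially many $O(\log n)$-bit read-write and compare-and-swap registers, in executions of any length. Thus compare-and-swap simulates every single-word instruction set on logarithmic-size words with polylogarithmic slowdown. The polynomial dependence on $b$ is necessary: a $b$-bit register with two instructions of consensus number one requires $\Omega(\sqrt{\min\{n,b\}})$ steps from the usual instructions on $O(b)$-bit words.

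## 1 Introduction

A multiprocessor offers a few atomic instructions, and every other atomic operation has to be built from them. Herlihy [13] showed that compare-and-swap suffices to build any object in a *wait-free* and *linearizable* way. Each operation then finishes regardless of the speed of the other processes, and appears to take effect at a single moment. His construction has processes help each other, and one process may have to read the pending operations of all $n$ processes.

Ellen et al. [7] observed that instructions which are weak in Herlihy's hierarchy can become universal when they are applied to the same register. Khanchandani and Wattenhofer [19] showed that this need not cost any time. Their instructions *half-max* and *max-write* each have consensus number one, and together implement compare-and-swap in $O(1)$ steps. They closed by asking whether weak instructions can be asymptotically faster than compare-and-swap, and which instruction set is best in general.

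A register with an arbitrary instruction set is just an object whose state fits in a word. Comparing all instruction sets therefore leads to a basic question about universal constructions:

*Can every single-word object be implemented from single-word compare-and-swap in polylogarithmically many steps?*

The obstacle is that $n$ pending operations, unlike $n$ additions, need not have a combined effect with a short description. To our knowledge, no sublinear bound was known.

In this paper, we answer the question positively. We implement every deterministic object with $b$-bit states and operations in $(b+\log n)^{O(1)}$ worst-case steps, using $O(\log n)$-bit registers. On logarithmic-size words, no single-word instruction set therefore beats compare-and-swap by more than a polylogarithmic factor. We also give two instructions of consensus number one that need $\Omega(\sqrt{\min\{n,b\}})$ steps to simulate. For $\log n\le b\le n$, the optimal step complexity of a universal construction for $b$-bit objects on $O(b)$-bit words is thus $b^{\Theta(1)}$.

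As usual, a step is an access to shared memory. Our construction uses exhaustive local computation, and its exponent is large. It bounds the communication that wait-freedom requires and is not meant as a practical algorithm.

## 2 Related Work

Herlihy's construction for small objects [14] has step complexity linear in $n$. Jayanti [15] proved an $\Omega(\log n)$ lower bound, and observed that the construction of Afek, Dauber and Touitou [1] can be made to match it if register size is unrestricted. That version needs words of $\Omega(n\log n)$ bits (see [25]). The construction of Fatourou and Kallimanis [9] takes a constant number of steps using fetch-and-add, again on words of $\Omega(n)$ bits. Later constructions address large objects [10] or unboundedly many processes [12]. Jayanti [16] also showed that constructions which treat the object as a black box need $\Omega(n)$ *local* time. That bound does not restrict the number of shared accesses.

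Polylogarithmic bounds are known for objects with structure. Chandra, Jayanti and Tan [5] handle *closed* objects, in which any two operations combine into one. Ellen and Woelfel [8] handle associative operations such as fetch-and-add. Khanchandani and Wattenhofer [20] used new instructions to obtain a queue with $O(\sqrt n)$ steps, and Naderibeni and Ruppert [25] later obtained a polylogarithmic queue from compare-and-swap. Our theorem assumes nothing about the transition function.

We use several known techniques. Lemma 2 adapts the spread-family method of Alweiss, Lovett, Wu and Zhang [2], in the form developed by Kupavskii and Zakharov [21]. Our mixing step is the halving used to build $\varepsilon$-approximations [23]. Our trackers and logs are versions of the double-refresh trees in [1, 11, 17, 25]. Distributing tasks by expanding graphs comes from work on the Write-All problem [6]. Section 8 uses round-robin helping [13] and the logging of steps from [4]. The lower bound adapts cell-probe arguments for polynomial evaluation [22, 24].

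## 3 An Overview of the Method

An implementation has two freedoms when many operations are pending. It may order them as it likes, and it may postpone some of them. We use these freedoms to *steer* the object to a state that is easy to predict.

Suppose that a large batch of operations has been divided into small groups that look statistically alike. We show that one group suffices to name a state that can be reached by executing a polylogarithmic fraction of the whole batch. The reason is that there are few states, so many different sequences lead to the same one. Only a small *kernel* of such a sequence is essential, and the rest can be replaced by operations from any other group. Applying this recursively describes a long execution by a binary tree of kernels. A process can jump over the batch by computing the root, and the owner of an operation finds its response along one path.

The owners must form the groups together, but none of them may wait. We distribute the work so that all of it is done once a small fraction of the owners have taken part. Those who come too early withdraw. Withdrawn and postponed operations try again at the next *level*. The number of operations falls geometrically from level to level.

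Section 4 gives the model, and Section 5 proves the statement about batches. Sections 6 and 7 present and analyze an algorithm for a bounded number of calls. Section 8 removes that restriction, and Section 9 proves the lower bound.

## 4 Model

A *$b$-bit object* has at most $2^b$ states and a set $O$ of at most $2^b$ operations, where an operation includes its arguments. Applying $a\in O$ in state $y$ determines a response and a new state $y\cdot a$. We extend this notation to sequences of operations. A *call* is one invocation of an operation.

There are $n$ asynchronous processes. A *step* is one atomic instruction on one shared register, and local computation is free. An implementation is *linearizable* if every completed call, and some of the pending calls, can be assigned a point in its duration so that the responses agree with executing the calls in that order. It is *wait-free with step complexity $T$* if every call returns within $T$ steps of its process.

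Sections 5 to 7 treat the *one-shot* problem. There are at most $N$ calls, where $N$ is a power of two. Each has its own process and a distinct identifier in $\{1,\dots,N\}$. The memory consists of write-once *cells*. A cell can be read, and *proposing* a value fills the cell if it is empty and otherwise does nothing.

Let $\lambda=b+\log N+2$. We write $\mathrm{poly}(\lambda)$ for $\lambda^{O(1)}$, with absolute constants. Whenever we choose an object with some property, we take the first one in a fixed order, so all processes make the same choice.

## 5 Batches

This section involves no concurrency. Put
$$r=4\lambda,\qquad \kappa=2(\lambda r)^2,\qquad d=8r^2\kappa .$$
Fix a nonempty set $U\subseteq O$. A *kernel* is a multiset of at most $r$ elements of $U$. We also regard tuples as multisets, and write $+$ for multiset union.

**Definition 1.** For states $y,z$ and a kernel $K$, define $y\xrightarrow{K}_j z$ by induction on $j$.

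- We have $y\xrightarrow{K}_0 z$ if $y\cdot a=z$ for some $a\in K$.
- A multiset *splits* for $(j,y,z)$ if it contains $K_1+K_2$, where $y\xrightarrow{K_1}_j y'$ and $y'\xrightarrow{K_2}_j z$ for some state $y'$.
- We have $y\xrightarrow{K}_{j+1}z$ if $K+W$ splits for $(j,y,z)$ for at least half of the tuples $W\in U^d$.

Informally, $y\xrightarrow{K}_j z$ says that $K$, helped by typical operations, leads from $y$ to $z$ in $2^j$ operations. The next lemma shows that a small sample contains such a kernel even when $2^j$ is large.

**Lemma 2.** *For every state $y$ and every $j<\lambda$, at least half of the tuples $X\in U^d$ contain a kernel $K$ with $y\xrightarrow{K}_j z$ for some $z$.*

*Proof.* Call $Z\in U^{2r}$ *bad* for $(j,y,z)$ if it splits for $(j,y,z)$ but contains no kernel $K$ with $y\xrightarrow{K}_{j+1}z$. We claim that, for each triple, a uniform $Z$ is bad with probability at most $\kappa^{-r}$.

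Suppose not. Choose a set $I$ of coordinates and values $K\in U^I$ that maximize $\kappa^{-|I|}p$, where $p=\Pr[Z\text{ is bad}\mid Z_I=K]$. The maximum exceeds $\kappa^{-r}$, so $|I|<r$ and $p>0$. By maximality, fixing $i$ further coordinates raises the conditional probability to at most $\kappa^ip$.

For each of the $q=2r-|I|$ other coordinates, draw $s=4r\kappa$ independent uniform candidates. This takes at most $d$ samples. Let $Y$ count the ways to choose one candidate per coordinate that complete $K$ to a bad tuple. Then $\mathbb EY=s^qp$.

At most $s^{2q-|J|}$ pairs of choices pick the same candidate on exactly the coordinates in $J$. Both choices of such a pair are bad with probability at most $\kappa^{|J|}p^2$. Summing over $J$ gives
$$\mathbb EY^2\le(\mathbb EY)^2(1+\kappa/s)^q\le e^{1/2}(\mathbb EY)^2 .$$
Hence $\Pr[Y>0]\ge e^{-1/2}>1/2$. Bad tuples split, so $y\xrightarrow{K}_{j+1}z$. But $p>0$ means that some bad tuple contains $K$. This contradiction proves the claim.

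Let $X'$ consist of the first $\lambda r$ entries of a uniform $X$. There are at most $2^{3\lambda}$ triples $(j,y,z)$ with $j<\lambda$. The probability that some $2r$ entries of $X'$ are bad for some triple is at most
$$2^{3\lambda}(\lambda r)^{2r}\kappa^{-r}=2^{-\lambda}\le 1/2 .$$

Assume that this does not happen. We show by induction on $j<\lambda$ that any $(j+1)r$ entries of $X'$ contain, for every $y$, a kernel $K$ with $y\xrightarrow{K}_j z$ for some $z$. For $j=0$, take any entry. Given $(j+2)r$ entries, find $K_1$ among them with $y\xrightarrow{K_1}_j y'$. At least $(j+1)r$ entries remain, and they contain $K_2$ with $y'\xrightarrow{K_2}_j z$. Extend $K_1+K_2$ to $2r$ of the given entries. This tuple splits and is not bad, so it contains the required kernel for $j+1$. ∎

We now replace randomness by a deterministic condition. The *requirements* of $U$ are the following subsets of $U^d$:

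- for each $y$ and $j<\lambda$, the set of tuples $X$ described in Lemma 2;
- for each valid relation $y\xrightarrow{K}_{j+1}z$ with $j+1<\lambda$, the set of $W$ such that $K+W$ splits for $(j,y,z)$.

There are $2^{\mathrm{poly}(\lambda)}$ requirements, and each contains at least half of $U^d$.

**Lemma 3.** *There is a family $\mathcal P(U)$ of $2^{\mathrm{poly}(\lambda)}$ subsets of $U$, each of size at least $|U|/(4d)$, with the following property. A multiset with at least $d$ elements in every $P\in\mathcal P(U)$ contains a member of every requirement.*

*Proof.* Fix a requirement. For $u\in U^i$, let $f(u)$ be the fraction of extensions of $u$ to length $d$ that lie in the requirement. Call $u$ *promising* if $f(u)\ge 1/2-i/(4d)$. The empty tuple is promising, and a promising tuple of length $d$ lies in the requirement.

For promising $u$ of length less than $d$, let $P_u=\{a: ua\text{ is promising}\}$. Since $f(u)$ is the average of the values $f(ua)$, we have $|P_u|\ge|U|/(4d)$. Let $\mathcal P(U)$ consist of these sets, over all requirements. Given the multiset, extend a promising tuple $d$ times. Each time, $P_u$ contains an element of the multiset that has not been used yet. ∎

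The operations in a batch need not resemble uniform samples from $O$, so we allow $U$ to shrink. Call $O$ *reachable*. If $U$ is reachable and nonempty and $P\in\mathcal P(U)$, call $U\setminus P$ reachable too. At most $4d\lambda$ successive removals are possible, since $2^b(1-1/(4d))^{4d\lambda}<1$. Therefore the family
$$\mathcal P=\{O\}\cup\bigcup_{U\ne\emptyset\text{ reachable}}\mathcal P(U)$$
has size $2^{\mathrm{poly}(\lambda)}$. Fix a power of two $g=\mathrm{poly}(\lambda)$ such that
$$4d\lambda(d+2\Delta)+\Delta\le \frac{g}{4\lambda},\qquad\text{where }\Delta=\lambda\sqrt{g\ln(2|\mathcal P|)}. \tag{1}$$
This is possible because $\mathcal P$ does not depend on $g$.

**Mixing.** A *batch* is a list of $k$ items, where $k$ is a power of two and $2g\le k\le N$. The items are distinct calls or blanks. A call lies in a set $P$ if its operation does, and a blank lies in no set.

Layer $0$ divides the batch into $k/g$ consecutive *groups* of $g$ items, indexed from $0$. To obtain layer $i+1$, take each pair of groups of layer $i$ whose indices differ only in bit $i$. Redistribute their items into two groups of size $g$, with the same two indices. Do this so that, for every $P\in\mathcal P$, each new group gets half of the pair's items in $P$, up to an error of $\Delta/\lambda$.

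Such a redistribution exists. Match the $2g$ items in pairs and separate each pair by a fair coin. By Hoeffding's inequality, a given $P$ fails with probability at most $1/(2|\mathcal P|^2)$.

The groups of layer $\log(k/g)$ are *final*. Each layer averages over one bit of the index and adds an error of at most $\Delta/\lambda$. So for every $P\in\mathcal P$, the count of each final group is within $\Delta$ of the average count of all groups.

**Lemma 4.** *Let $y$ be a state, let $m=k/(2g)$, and let $G_0,\dots,G_{m-1}$ be any distinct final groups of a batch. These determine a sequence $\sigma$ of distinct calls from the groups such that:*

1. *Either $\sigma$ has $m$ calls, or $\sigma$ is empty and the batch has at most $k/(4\lambda)$ calls.*
2. *The state $y\cdot\sigma$ can be computed from $y$, $k$ and $G_0$.*
3. *Given $y$, $k$, $v$ and a call $x\in G_v$, reading at most $\lambda$ of the groups suffices to decide whether $x$ occurs in $\sigma$ and, if so, to compute the state just before it.*

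*Proof.* Start with $U=O$. While $U$ is nonempty and some $P\in\mathcal P(U)$ contains fewer than $d+2\Delta$ items of $G_0$, replace $U$ by $U\setminus P$.

Suppose that $U$ becomes empty. The removed sets cover $O$, so $G_0$ has at most $4d\lambda(d+2\Delta)$ calls. By (1), the average group has at most $g/(4\lambda)$ calls. We let $\sigma$ be empty.

Otherwise, every final group has at least $d$ items in every $P\in\mathcal P(U)$. By Lemma 3, every final group contains a member of every requirement of $U$. Take a complete binary tree with $m$ leaves and number its inner nodes $1,\dots,m-1$. We label each node of height $j$ with a valid relation $y'\xrightarrow{K}_j z'$, where $K$ is a set of calls.

The root gets a label $y\xrightarrow{K}_{\log m}z$ with $K\subseteq G_0$, which exists by a requirement of the first kind. Suppose that inner node $v$ has the label $y'\xrightarrow{K}_{j+1}z'$. The calls of $K$ come from $G_0$ and the groups of proper ancestors of $v$, so $K$ is disjoint from $G_v$. By a requirement of the second kind, $K\cup G_v$ contains disjoint sets $K_1,K_2$ with
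$$y'\xrightarrow{K_1}_j y''\qquad\text{and}\qquad y''\xrightarrow{K_2}_j z' .$$
These are the labels of the two children.

At each leaf, choose a call from its kernel that performs its transition. Let $\sigma$ list these calls from left to right. The transitions fit together, so $y\cdot\sigma=z$. Both $U$ and $z$ were computed from $y$, $k$ and $G_0$ alone.

A call of $G_v$ can enter a kernel only at a child of $v$, or at the root if $v=0$. From any node it passes to at most one child. So it occurs at most once in $\sigma$. To locate it, compute the labels from the root to $v$ and then follow the call downwards. This reads $G_0$ and the groups on one path. ∎

## 6 Algorithm

**Chains.** A *chain* is an array of cells with a *rule*, which is a read-only procedure that computes the next entry. Entry $0$ is filled initially. The function `last()` uses doubling and bisection to return an entry $t$ that it saw filled, having also seen entry $t+1$ empty. To *extend* the chain, a call obtains $t$ from `last()`, evaluates the rule, and proposes the result for entry $t+1$. The function `sync()` extends the chain twice.

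**Trackers.** A *tracker* monitors a list of *tests*, which are read-only procedures that pass or fail. It is a balanced binary tree with a chain at each node. The rule at leaf $i$ runs test $i$. The rule at an inner node records `last()` of both children and the sum of their numbers of passed tests. Entry $0$ of each chain reports no passed test. The function `refresh(i)` syncs the chains from leaf $i$ up to the root.

An entry of the root is a *view*, and to *fetch* a view is to call `last()` there. A view fixes one result for each test. By descending through it, one can read a result, count the passed tests before a given index, or select the $i$th passed or failed test, in $O(\lambda)$ steps.

**Levels and logs.** There are $8g\lambda$ levels. Each level has a *log* and, for each call, a cell that serves as its *withdrawal flag*. To append itself to the log, call $x$ writes its operation into a designated cell and refreshes test $x$ of a tracker. This test checks that the cell is filled.

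The log orders the calls by the first view that contains them, breaking ties by identifier. Positions start at $0$ and never change. A fetched view gives the length of the log. Binary searches over views and identifiers give the position of a call and the call at a position.

**Blocks.** A *block* of a level is an interval $[i2^j,(i+1)2^j)\subseteq[0,N)$ of positions. We say that it contains the calls at these positions. It is *large* if its size is at least $2g$, and *small* otherwise. Each large block has a cell for every group of every mixing layer. It also has a tracker with one test per final group. The test reads the cell of the group and then the flags of its calls. It passes if the cell is filled and none of these flags is set.

**Rounds.** One chain, *Main*, holds the state of the object. Its entries are called *rounds*. A round stores a state and a log length $c$ for each level. Round $0$ has the initial state and zero lengths. The maximal blocks inside $[0,c)$ are *current* in the round. There are at most $\lambda$ of them per level.

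A round may *serve* a current block. A call in block $I$ is *available* for $I$ if no proper sub-block of $I$ that contains it has been served. A call is *closed* in round $t$ if some block containing it has been served in a round up to $t$.

The rule of Main starts from the state $y$ of the preceding round and fetches the log lengths. It then treats each current block $I$ that has not yet been served, in a fixed order.

- If $I$ is small, it is served. Let $\sigma$ list its available calls.
- If $I$ is large, fetch a view of its tracker. The block is served if at least $m=|I|/(2g)$ groups pass. In that case, let $\sigma$ be given by Lemma 4 for $y$ and the first $m$ passing groups.

When $I$ is served, we say that the calls of $\sigma$ are *used*. The rule stores a record for $I$, consisting of $y$ and the view, if any. It then replaces $y$ by $y\cdot\sigma$. For a large block, this reads only one group. The last value of $y$ is the state of the new round.

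A record is copied to later rounds as long as its block is current. The rounds in which a block is current form an interval, so its record can be found by binary search on the lengths. Once $I$ has become current, its proper sub-blocks are never current again, and availability for $I$ is fixed.

**Preparing a block.** The batch of a large block $I$ consists of its calls, with the unavailable ones replaced by blanks. The function `prepare(I)` goes through at most $\lambda$ *stages*. There is one stage for each mixing layer, with one task per group: compute the group and propose it to its cell. A last stage has one task per final group: refresh its test. A task may be performed many times.

Let $k=|I|$, $D=4g\lambda^3$ and $\varepsilon=2/D$. For each $1\le u\le k$, fix sets $\Gamma_u(p)\subseteq\{1,\dots,u\}$ of size at most $D$, one for each position $p\in I$, such that

> (2) the sets of any more than $\varepsilon k$ positions together cover more than $u/2$ elements.

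Such sets exist. If each position draws $D$ independent uniform elements, a union bound over sets of positions and sets of elements shows that (2) fails with probability less than $2^k2^u2^{-D\varepsilon k}\le1$.

Each stage has a mark for each task, a tracker for these marks, and cells $B_1,B_2,\dots$. The call at position $p$ runs the stage in phases $i=0,1,\dots$. The *list* of phase $0$ contains all tasks. The list of phase $i>0$ contains the tasks that are unmarked in the view stored in $B_i$. If the list is empty, the call goes to the next stage. If the list has length $u>0$, the call does the following.

1. It performs the tasks whose ranks in the list lie in $\Gamma_u(p)$. After each task, it sets the mark and refreshes its test.
2. It fetches a view. If more than $u/2$ tasks are unmarked in it, the call *quits*, and `prepare` returns false. Otherwise, it proposes the view to $B_{i+1}$ and goes to the next phase.

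After the last stage, `prepare` returns true.

**Tracing.** The function `trace(I,x)` follows call $x$ through the layers of $I$. In each layer, it reads the at most two cells that could contain $x$. It returns the index of the final group of $x$, or fails if it does not find $x$ in some layer.

**Algorithm 1.** The code of call $x$ with operation $a$. Blocks and flags refer to level $\ell$.

```
 1  for ℓ = 1, ..., 8gλ:
 2      append x to the log of level ℓ;  Main.sync()
 3      while x is not closed in the round Main.last():
 4          I ← the current block containing x in that round
 5          if prepare(I) = false: break
 6          Main.sync()
 7      set the withdrawal flag of x
 8      for each large block I containing x:
 9          if trace(I,x) returns i: refresh(i) in the tracker of I
10      Main.sync()
11      if x is used at this level in a round up to Main.last():
12          return its response
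```

Only the smallest served block containing $x$ can use $x$. In Lines 11 and 12, the call finds the record of this block, if there is one. For a small block, it recomputes $\sigma$. For a large block, it traces its group, finds the rank of that group among the passing groups of the recorded view, and applies Lemma 4(3). If the trace fails or the group is not among the first $m$ passing groups, then $x$ is not used.

## 7 Analysis

We first show that chains and trackers report recent information.

**Lemma 5.**

1. *After a `sync` finishes, any entry returned by a subsequent `last()`, and every later entry, comes from an evaluation that began after the `sync` began.*
2. *A view fetched after `refresh(i)` finishes reports a run of test $i$ that began after the refresh began.*
3. *If a test checks a condition that stays true once it is true, then a pass in one view is also a pass in all later views.*

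*Proof.* Let $t$ be the last filled entry when the sync begins. Its two extensions ensure that entries $t+1$ and $t+2$ are filled. An evaluation for entry $t+2$ or later begins only after entry $t+1$ is filled. This proves (1), and (2) follows by applying (1) from the leaf to the root.

The evaluation of an entry begins after the preceding entry is filled. So the recorded child indices never decrease, and later entries of a leaf come from later runs of its test. This proves (3). ∎

In particular, the log lengths never decrease from round to round, and a call has a current block after Line 2. The block in Line 4 is large, because small current blocks are always served.

**Lemma 6.** *A call passes a stage only after all its tasks have been completed. At most $|I|/(2g\lambda)$ calls ever quit in `prepare(I)`.*

*Proof.* A task is marked only after it has been completed, which gives the first claim. The list at least halves in each phase, so a stage has at most $\lambda$ phases with a nonempty list.

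Suppose that more than $\varepsilon|I|$ distinct calls quit in the same phase. Consider the one that starts fetching its view last. By then, all of them have refreshed their marks. By (2) and Lemma 5, its view leaves fewer than $u/2$ tasks unmarked, so it does not quit. This is a contradiction. Summing over stages and phases gives at most $\lambda^2\varepsilon|I|=|I|/(2g\lambda)$ calls. ∎

**Lemma 7.** *Suppose that a call finishes Line 6 for block $I$ and then reads round $t$ in Line 3. Then $I$ has been served by round $t$ or is not current in it. Hence the while loop has at most $\lambda$ iterations.*

*Proof.* Suppose that $I$ is current and unserved in round $t$. By Lemma 5, this round was evaluated after `prepare(I)` returned true. At that time, every final group had been written and its test had subsequently been refreshed. So a group fails in the view fetched for round $t$ only if it contains a call $x'$ that set its flag before round $t$ was filled.

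Such a call $x'$ is available for $I$, and it left its loop having seen only rounds before $t$. In those rounds, any current block containing $x'$ was contained in $I$. None of these blocks had been served, by availability and our assumption on $I$. So $x'$ was not closed, and it must have quit in a block $J\subseteq I$.

The sizes of the blocks $J\subseteq I$ sum to at most $\lambda|I|$. By Lemma 6, there are at most $|I|/(2g)$ such calls. At least half of the $|I|/g$ groups therefore pass, and round $t$ serves $I$. This is a contradiction. It follows that each further iteration of the loop has a strictly larger block. ∎

The next two lemmas show that every completed call is used exactly once.

**Lemma 8.** *A call that fails the check in Line 11 is never used at that level. Every call is used at most once.*

*Proof.* Let $x$ read round $t$ in Line 11, and suppose that a later round uses $x$ by serving a block $I$ of this level.

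If $I$ is small, the current block of $x$ in round $t$ is contained in $I$ and has already been served. Then either $I$ is not served again or $x$ is unavailable for it. So $I$ is large.

By Lemma 5, the later round fetched its view after $x$ finished Lines 8 and 9. If the trace of $x$ in $I$ succeeded, the view reports a test of its group that began after the flag was set. Otherwise, some cell on the path of $x$ through the layers was still empty after the flag was set. Layers are filled in order, so the final group of $x$ was also empty then. Any test that finds this group filled therefore finds the flag set. In both cases the group fails, so $x$ is not used.

Within a level, only one block can use $x$, and it does so at most once. We have just shown that a call which enters the next level is never used at the present one. ∎

**Lemma 9.** *No call leaves the last level without returning.*

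*Proof.* Let $N_\ell$ calls enter level $\ell$ during the execution. Let $Y$ of them be used there, and let $N_{\ell+1}$ leave it without returning. By Lemma 8, $N_{\ell+1}\le N_\ell-Y$.

The blocks that are ever current lie in $[0,N_\ell)$, so their sizes sum to at most $\lambda N_\ell$. By Lemma 6, at most $N_\ell/(2g)\le N_\ell/4$ calls quit.

Any other call that moves on is closed and unused. Charge it to the smallest served block $I$ containing it. The call is available for $I$, so $I$ is large. If the sequence of $I$ is empty, then $I$ is charged at most $|I|/(4\lambda)$ times by Lemma 4. Otherwise, $I$ uses $|I|/(2g)$ calls and is charged at most $|I|$ times. Hence
$$N_{\ell+1}\le N_\ell/4+N_\ell/4+2gY .$$

If $Y\le N_\ell/(8g)$, this is at most $3N_\ell/4$. If not, we use the first bound. In both cases $N_{\ell+1}\le(1-1/(8g))N_\ell$. After $8g\lambda$ levels, at most $Ne^{-\lambda}<1$ calls remain. ∎

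**Theorem 10.** *Algorithm 1 is a wait-free and linearizable one-shot implementation of any $b$-bit object. It takes $\mathrm{poly}(\lambda)$ steps per call and uses $(N\lambda)^{O(1)}$ cells of $\mathrm{poly}(\lambda)$ bits.*

*Proof.* Linearize a used call when the round that uses it is filled. Within a round, follow the order of the served blocks and of their sequences $\sigma$. This point comes after the call wrote its operation for the log and before it returns. By Lemmas 8 and 9, each completed call is linearized exactly once, and each pending call at most once.

By induction and Lemma 4(2), the state of each round is the result of all calls linearized so far. The same holds for the state in each record, at its place within the round. The responses are then correct by Lemma 4(3).

By Lemma 7, a call performs $\mathrm{poly}(\lambda)$ tasks and chain extensions. So each chain has at most $N\,\mathrm{poly}(\lambda)$ entries, and each search in it takes $O(\lambda)$ probes. Each test, rule and task consists of $\mathrm{poly}(\lambda)$ cell accesses and searches. Each cell holds at most $\mathrm{poly}(\lambda)$ operations, states and indices. The number of chains and other cells is polynomial in $N$ and $\lambda$. ∎

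## 8 Unbounded Executions

We now run a sequence of one-shot instances in bounded memory. We use variables that support load-linked (LL), store-conditional (SC) and validate. An SC or a validation succeeds exactly if there has been no successful SC on the variable since the caller's last LL. Such a variable with $W$-bit values has a deterministic, wait-free and linearizable implementation with $O(W)$ steps per operation, from $(nW)^{O(1)}$ read-write and compare-and-swap registers of $O(\log n)$ bits [3, 18].

**Running a call jointly.** Any number of processes can run the same one-shot call. Give the call an extra cell for each of its steps. After performing a read, a runner proposes the outcome to the extra cell and adopts the outcome stored there. Repeating a proposal is harmless.

Place each read at the moment of the read whose outcome was stored, and each proposal at its first performance. These moments occur in program order. So the runners together produce a legal execution of a single call.

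**Epochs.** Number the processes $0,\dots,n-1$. Extend the state $y$ of the object by a counter $c\in\{0,\dots,n\}$, and call the extended object *open* while $c<n$. It has three kinds of operations.

- `look()` returns $(y,c)$.
- `tick(i)`, for $i<n$, increments $c$ if $c=i$.
- `do(a)` applies $a$ and returns its response if the object is open. Otherwise, it has no effect and returns *late*.

This is an $O(b+\log n)$-bit object. A variable $E$ holds $(e,y_e,y_{e-1})$, where $e$ is the present *epoch*, initially $0$, and $y_0$ is the initial state. Instance $e$ is a one-shot implementation of the extended object with initial state $(y_e,0)$. Its calls are linearized as in Theorem 10.

A variable $R[p]$ holds the request of process $p$. A request is *unbound*, *bound* to a call of some instance, or *done*. Initially it is done. Only $p$ changes a done value. A new call is named by its creator and a local counter, which the creator resets whenever it links to $E$.

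**Algorithm 2.** The code of process $q$. Inside `attempt`, the process validates $E$ after each LL on another variable, and abandons the attempt if validation fails.

```
operation(a):
    R[q] ← (a, unbound)
    repeat attempt() until R[q] is done
    return the response in R[q]

attempt():
    if q has no valid link to E: LL(E)         // let e be the linked epoch
    (y,c) ← look() on instance e
    if c = n:  clean();  SC(E, (e+1, y, y_e))
    else:      help(q);  help(c);  tick(c) on instance e

help(p):
    repeat three times:
        v ← LL(R[p]);  if v is done: return
        if v is bound: run its call to the end
        if v is bound and its call returned ρ ≠ late:  SC(R[p], (done, ρ))
        else:  SC(R[p], (v.a, bound to a new call do(v.a) of instance e))
```

An SC *belongs* to the epoch that was validated after its LL. We will repeatedly use the following fact.

> (3) Of the successful SCs that attempts perform on a variable during epoch $e$, all but possibly the first belong to epoch $e$.

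Indeed, the LL and validation of each later one come after the first.

**Reusing memory.** Let $Z$ be the number of cells of an instance. We keep three banks of $Z$ variables, and instance $e'$ uses bank $e'\bmod 3$. A variable is blank or holds a value tagged with an instance number. It counts as filled for instance $e'$ only if its tag is $e'$.

A read is an LL. A proposal makes two tries, each consisting of an LL and, if the cell is not filled, an SC. It then validates $E$ once more. The function `clean()` makes two such tries to blank variable $\lfloor e/3\rfloor\bmod Z$ of bank $(e+1)\bmod3$, whatever its content.

**Lemma 11.** *As long as attempts in each epoch $e$ access only instances $e$ and $e-1$, the banks correctly implement their cells. Epoch numbers and tags can be stored modulo $6Z$.*

*Proof.* No variable has tag $e'$ before epoch $e'$. A value with this tag is not overwritten during epochs $e'$ and $e'+1$, because the overwriting process would have to read it and then validate a later epoch.

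Suppose that both SCs of a completed proposal fail. Then two other SCs succeeded during its epoch. By (3), the second belongs to that epoch and so fills the cell. A proposal therefore either fills the cell at its own SC or ends with the cell already filled. An abandoned proposal takes effect at its SC or not at all. If that happens after epoch $e'+1$, its tag is ignored.

Before epoch $e$ ends, the process that ends it runs `clean()`. By (3), some SC belonging to epoch $e$ blanks the chosen variable. All later successful SCs on it belong to epochs at least $e$, and so write tags at least $e-1$. Each variable is cleaned once in every $3Z$ epochs. During epoch $e$, all tags in the banks thus lie in $[e-3Z-1,e]$, and their residues modulo $6Z$ are distinct. ∎

**Lemma 12.** *During epoch $e$, every bound request is bound to instance $e$ or $e-1$. Every request that is pending when epoch $e$ starts is done before it ends.*

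*Proof.* We use induction on $e$. A request bound to instance $e'$ was already pending in epoch $e'$. If $e'\le e-2$, it was done by the end of epoch $e'+1$. This gives the first claim.

Suppose that `help(p)` runs to its end within epoch $e$, and that instance $e$ is still open then. We show that a request of $p$ that was pending at its start is done at its end. Otherwise, each of the three iterations contains a successful SC on $R[p]$ by some process. Consider the first three such SCs. By (3), the second and third belong to epoch $e$. The second binds the request to instance $e$. The process performing the third has run that call while the instance was open, so it writes a response. This is a contradiction.

Epoch $e$ ends only after the counter reaches $n$. For each $p$, the process whose `tick(p)` increments the counter has just completed `help(p)` in this epoch, with the instance open. This gives the second claim. ∎

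We can now state the main theorem.

**Theorem 13.** *Every $b$-bit object has a deterministic, wait-free and linearizable implementation for $n$ processes with step complexity $(b+\log n)^{O(1)}$. It uses $(nb)^{O(1)}$ read-write and compare-and-swap registers of $O(\log n)$ bits, and supports any number of operations.*

*Proof.* An attempt that is not abandoned ensures that the counter passes the value it saw, or that the epoch ends. So a process makes at most $n+1$ attempts per epoch. Each attempt creates at most eight calls. We can therefore take $N=O(n^2)$ in Theorem 10, and an attempt costs $(b+\log n)^{O(1)}$ steps. The space bound follows from Lemmas 11 and 12.

By the proof of Lemma 12, an attempt of $q$ ends with its request done, its instance no longer open, or its epoch over. So within two attempts, the request is done or the epoch advances. After two advances, the request is done by Lemma 12. An operation thus makes at most four attempts.

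A request is rebound only after its previous call has returned *late*. So at most one of its calls takes effect. If the request is done, exactly one did, and it supplied the response. That call was run only after being bound to the request, so its linearization point lies within the operation. The calls of instance $e$ that take effect do so during epoch $e$, and instance $e+1$ starts from the resulting state. These points therefore form a linearization. ∎

**Corollary 14.** *Consider any set of deterministic instructions that each act on one $w$-bit register and are specified, with their arguments, by $O(w)$ bits. A deterministic algorithm using these instructions can be run with slowdown $(w+\log n)^{O(1)}$ using only read, write and compare-and-swap. The same holds using only read, write, half-max and max-write, on registers of size logarithmic in $n$ and the length of the execution.*

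*Proof.* Each register is an $O(w)$-bit object, and we replace it using Theorem 13. For the second claim, we then replace each compare-and-swap register by the wait-free and linearizable $O(1)$-step implementation of [19]. ∎

## 9 Lower Bound

We now show that the dependence on $b$ must be polynomial. Let $\mathbb F$ be the field with $2^{\lfloor b/2\rfloor}$ elements. Consider a register holding $(x,y)\in\mathbb F^2$, where initially $y=1$. Besides read, it supports two instructions that return nothing:
$$\mathtt{set}(v):\ x\leftarrow v,\qquad\qquad \mathtt{scale}(a):\ y\leftarrow y\,(x-a).$$
Two `set` instructions overwrite each other, and two `scale` instructions commute. By Herlihy's argument [13], each of them together with read has consensus number one.

We allow the base registers to support read, write, swap, fetch-and-add, compare-and-swap, half-max and max-write. Here half-max$(u)$ raises the first half of a register to at least $u$, and max-write$(u,v)$ writes $(u,v)$ if $u$ is at least the first half.

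**Theorem 15.** *Every deterministic, wait-free and linearizable implementation of this object for $n$ processes, from $2^{O(b)}$ such registers of $O(b)$ bits, has step complexity $T=\Omega(\sqrt{\min\{n,b\}})$.*

*Proof.* Let $k=\lfloor\min\{n,b\}/20\rfloor$. We may assume that $k$ is large and $T\le\sqrt k$. Split $\mathbb F$ into two halves $A$ and $X$.

*The executions.* Given $a\in A^k$, slow process $i$ calls $\mathtt{scale}(a_i)$. There are also $T+1$ *turns*. In turn $t$, a fresh process runs alone. It calls $\mathtt{set}(x_t)$ with $x_t\in X$, and then reads a value with second field $y_t$. Put $y_0=1$. Since $A$ and $X$ are disjoint, every $y_t$ is nonzero.

After each of the first $T$ turns, every unfinished slow process takes one step. On each register, we order these steps as follows.

1. First come the reads, and the compare-and-swaps that would not change the present value.
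2. Next come the other compare-and-swaps, by identifier. Only the first of them succeeds.
3. Last come the remaining instructions, grouped by kind in a fixed order and then by identifier.

A run of instructions of one kind in the last part changes the register like a single instruction of that kind. So the effect of the last part has an $O(b)$-bit description.

Fix a linearization of each execution. All slow calls lie between the first and the last `set`. So for some $t$, the set $L$ of slow calls linearized between the `set` calls of turns $t$ and $t+1$ has size at least $k/T$. By averaging, we can fix $t$ and all $x_j$ with $j\ne t$ so that this holds for at least a $1/T$ fraction of the pairs $(a,x_t)$. Call $a$ *good* if it holds for at least a $1/(2T)$ fraction of the values $x_t$. At least $|A|^k/(2T)$ vectors are good.

*A table.* For each $a$, form a table from the configuration just before turn $t$. Its entry for a register gives the value of the register and the effect of the pending instructions in part 3. Its entry for a register and a value $v$ gives the result of part 2 if the register holds $v$ after turn $t$. The *default* entries describe initial values and no change.

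The table does not depend on $x_t$. Each non-default entry is caused by a separate step, so there are at most $kT+2T(T+1)\le5k^2$ of them. Given $x_t$, we can simulate turns $t$ and $t+1$, and obtain $y_{t+1}$, with at most $6T$ lookups.

*Few entries determine many values.* Fix a good $a$, and classify the values $x_t$ with $|L|\ge k/T$ by two pieces of data. The first is the set $J$ of non-default entries looked up. The second states, for each slow call, whether it is linearized between the reads of turns $t-1$ and $t+1$ and, if so, under which of $x_{t-1},x_t,x_{t+1}$. (For $t=1$, the interval starts with the execution.) There are at most $(5k^2+1)^{6T}4^k$ classes. As $k$ is large, some class contains at least $8^{-k}|X|$ values.

On this class $L$ is fixed, and $y_{t-1}$ does not depend on $x_t$. Hence $y_{t+1}=Q(x_t)$ for a single polynomial
$$Q(\xi)=\gamma\prod_{i\in L}(\xi-a_i),\qquad\gamma\ne0 .$$
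Let $f_J(x_t)$ be the output of the simulation when all entries outside $J$ are replaced by their defaults, or $0$ if it gives no output within $6T$ lookups. Then $f_J$ agrees with $Q$ on the class. The addresses and contents of the entries in $J$ describe $f_J$ in $O(Tb)$ bits.

Fewer than $M=2\cdot8^k$ polynomials of degree at most $k$ can each agree with a given function on $8^{-k}|X|$ points. Indeed, two of them agree on at most $k$ points, so $M$ of them would give $|X|\ge2|X|-M^2k/2$. This is false because $|X|\ge2^{10k-1}$.

*Counting.* A good $a$ is determined by $f_J$, the choice of $Q$, the set $L$, an assignment of roots of $Q$ to $L$, and the coordinates outside $L$. Since $|L|\ge k/T$,
$$\frac{|A|^k}{2T}\le 2^{O(Tb)}\cdot M\cdot2^k\cdot|A|^k\left(\frac{k}{|A|}\right)^{k/T}.$$
We have $k\le b$ and $\log(|A|/k)=\Omega(b)$. Taking logarithms gives $kb/T=O(Tb)$, so $T=\Omega(\sqrt k)$. ∎

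## 10 Conclusion

The number of steps needed for a universal construction is governed by the size of the object, and the number of processes enters only polylogarithmically. On logarithmic-size words, compare-and-swap is a best single-word instruction up to polylogarithmic factors. So is the pair half-max and max-write, in executions of polynomial length. On words of $n^{\Omega(1)}$ bits, two other instructions of consensus number one are polynomially faster than both.

Three questions remain. The exponents in Theorems 13 and 15 are far apart, and we do not know whether $O(\log n)$ steps suffice when $b=O(\log n)$. Our bound depends on the size of the whole state, so it gives nothing for a large data structure treated as one object. Finally, it would be useful to know for which objects the kernels of Section 5 can be found with little local computation.

## References

1. Y. Afek, D. Dauber, D. Touitou. Wait-free made fast. STOC 1995.
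2. R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Annals of Mathematics*, 2021.
3. J. H. Anderson, M. Moir. Universal constructions for multi-object operations. PODC 1995.
4. N. Ben-David, G. E. Blelloch, Y. Wei. Lock-free locks revisited. PPoPP 2022.
5. T. D. Chandra, P. Jayanti, K. Tan. A polylog time wait-free construction for closed objects. PODC 1998.
6. B. S. Chlebus, D. R. Kowalski. Cooperative asynchronous update of shared memory. STOC 2005.
7. F. Ellen, R. Gelashvili, N. Shavit, L. Zhu. A complexity-based hierarchy for multiprocessor synchronization. PODC 2016.
8. F. Ellen, P. Woelfel. An optimal implementation of fetch-and-increment. DISC 2013.
9. P. Fatourou, N. D. Kallimanis. A highly-efficient wait-free universal construction. SPAA 2011.
10. P. Fatourou, N. D. Kallimanis, E. Kanellou. An efficient universal construction for large objects. arXiv:2001.03457.
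11. P. Fatourou, E. Ruppert. Lock-free augmented trees. DISC 2024.
12. V. Hadzilacos, M. Thiessen, S. Toueg. Generalized compare-and-swap and space-efficient universal constructions for the infinite-arrival model. arXiv:2605.19237.
13. M. Herlihy. Wait-free synchronization. *ACM TOPLAS*, 1991.
14. M. Herlihy. A methodology for implementing highly concurrent data objects. *ACM TOPLAS*, 1993.
15. P. Jayanti. A time complexity lower bound for randomized implementations of some shared objects. PODC 1998.
16. P. Jayanti. A lower bound on the local time complexity of universal constructions. PODC 1998.
17. P. Jayanti. f-arrays: implementation and applications. PODC 2002.
18. P. Jayanti, S. Petrovic. Efficient wait-free implementation of multiword LL/SC variables. ICDCS 2005.
19. P. Khanchandani, R. Wattenhofer. Reducing compare-and-swap to consensus number one primitives. arXiv:1802.03844.
20. P. Khanchandani, R. Wattenhofer. On the importance of synchronization primitives with low consensus numbers. ICDCN 2018.
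21. A. Kupavskii, D. Zakharov. Spread approximations for forbidden intersections problems. arXiv:2203.13379.
22. K. G. Larsen. Higher cell probe lower bounds for evaluating polynomials. FOCS 2012.
23. J. Matoušek. Approximations and optimal geometric divide-and-conquer. STOC 1991.
24. P. B. Miltersen. On the cell probe complexity of polynomial evaluation. *Theoretical Computer Science*, 1995.
25. H. Naderibeni, E. Ruppert. A wait-free queue with polylogarithmic step complexity. PODC 2023. arXiv:2305.07229.
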